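\documentclass[a4paper,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Pic}{Pic}
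\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Fujita's conjecture for varieties of generalized Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the powers of an ample line bundle $L$ on a projective
deformation of a generalized Kummer variety of dimension $2n$. We show
that $L^m$ is globally generated for $m\ge n+1$ and very ample for
$m\ge 2n+2$, with no genericity assumption. Thus Fujita's very
ampleness conjecture holds for the whole deformation type, and global
generation holds with about half of Fujita's bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety with an ample line
bundle $L$. Fujita \cite{fujita1} conjectured that $K_X\otimes L^m$ is
globally generated for $m\ge\dim X+1$, and very ample for
$m\ge\dim X+2$. For global generation, a linear bound was recently
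found by Han \cite{han}, and the conjectured bound is proved in the
preprint \cite{openai}. The very ampleness conjecture is open, as far
as we know. When $K_X$ is trivial, global generation and
Castelnuovo--Mumford regularity give very ampleness only for
$m>(\dim X+1)^2$. In particular, one may ask:

\begin{question}\label{q}
Let $X$ be a projective irreducible symplectic manifold of dimension
$2n$, and let $L$ be ample. Is $L^m$ very ample for all $m\ge 2n+2$?
\end{question}

For K3 surfaces the answer is yes, by Saint-Donat \cite{saintdonat}. We
consider the manifolds of \emph{Kummer type}. These are the
deformations of Beauville's generalized Kummer varieties
\cite{beauville}, the fibres of the summation map $A^{[n+1]}\to A$ for
an abelian surface $A$ and $n\ge2$. Rie\ss{} \cite{riess} showed that an
ample linear system on such a manifold has no base divisor. Varesco
\cite{varesco} and Pilastro \cite{pilastro} proved global generation,
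and the latter also very ampleness, for the \emph{general} member of
many polarized families. They check the property on a generalized
Kummer variety and use that it is open, so their method does not reach
the special members. Our result covers all of them:

\begin{theorem}\label{thm:main}
Let $X$ be a projective manifold of Kummer type, of dimension
$2n\ge4$, and let $L$ be an ample line bundle on $X$.
\begin{enumerate}
\item $L^m$ is globally generated for all $m\ge n+1$.
\item $L^m$ is very ample for all $m\ge 2n+2$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Both parts of Fujita's conjecture hold for every projective manifold of
Kummer type.
\end{corollary}

In section \ref{sec:construction} we realize $X$ as an Albanese fibre
of a moduli space of stable objects in a $2$-Calabi--Yau category. The
idea of obtaining such categories from involutions of derived
categories of K3 surfaces is due to Bayer, Perry, Pertusi and Zhao (see
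the survey \cite{pertusi}). We need the realization for every pair
$(X,L)$ and know of no written proof, so we include one.

The theorem is proved in section \ref{sec:theta}, using determinantal
sections in the manner of Faltings \cite{faltings}. Effective results
for such sections are known on moduli of bundles on curves, by Esteves
and Popa \cite{estevespopa}, and on quiver moduli \cite{belmans}. Our
estimates come from Mukai's symplectic form \cite{mukai}, used as in
Mumford's work on zero-cycles \cite{mumford}, and from an analogue of
the Hecke curves of Narasimhan and Ramanan \cite{hecke}.

\section{Preparation}

We work over $\CC$. We write $D(Y)$ for the bounded derived category of
a smooth variety $Y$, with its usual enhancement. A \emph{root} in a
lattice is a vector of square $-2$. The \emph{stable factors} of an
object are the Jordan--H\"older factors of its Harder--Narasimhan
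factors. Central charges are identified with vectors by means of the
Mukai pairing.

This section collects the known results that we use.

\subsection{Stability conditions on K3 surfaces}

Let $S$ be a projective K3 surface, and let $\Stab^\dagger(S)$ be
Bridgeland's component of its space of stability conditions. Let
$\mathcal P_0^+(S)$ be the set of vectors in the complexified algebraic
Mukai lattice whose real and imaginary parts span a positively oriented
positive plane, orthogonal to no algebraic root.

\begin{theorem}[Bridgeland \cite{bridgeland}, Hartmann \cite{hartmann},
Huybrechts \cite{conway}]\label{thm:k3}
The central charge defines a covering
$\Stab^\dagger(S)\to\mathcal P_0^+(S)$. Let $\sigma\in\Stab^\dagger(S)$
and $\sigma'\in\Stab^\dagger(S')$. Any Hodge isometry of Mukai lattices
that matches their central charges is induced by an equivalence
$D(S)\to D(S')$ taking $\sigma$ to $\sigma'$, and this equivalence is
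unique up to isomorphism.
\end{theorem}

Now let $\cS\to B$ be a family of K3 surfaces over a smooth connected
curve, with a relatively ample class $h$.

\begin{theorem}[Bayer, Lahoz, Macr\`i, Nuer, Perry, Stellari
\cite{families}]\label{thm:families}
\leavevmode
\begin{enumerate}
\item For $t\gg0$, the standard stability conditions on the fibres,
with central charge $\exp(ith)$, form a stability condition over $B$.
\item Suppose a stability condition over $B$ has the support property
for a quadratic form $Q$. Then a neighbourhood of it, in the space of
stability conditions over $B$, is a covering of a component of the set
of central charges on whose kernel $Q$ is negative definite.
\item The semistable objects of given class and phase form an algebraic
stack of finite type over $B$, which satisfies the existence part of
the valuative criterion. If all of them are stable, the coarse moduli
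space is proper over $B$. The Quot spaces of objects in the heart
satisfy both parts of the valuative criterion.
\end{enumerate}
\end{theorem}

\subsection{Equivariant categories}\label{sec:equivariant}

Let $\cK$ be the kernel of a relative autoequivalence $\tau$ of
$D(\cS)$, with $\cK\circ\cK\cong\OO_\Delta$. By Bayer and Perry
\cite[sec.~3]{bayerperry}, the obstruction to making $\tau$ an action
of $\ZZ/2$ lies in $H^3(\ZZ/2,\OO(B)^*)=\{\pm1\}$, so it can be tested
on one fibre. On a fibre the action is unique, since
$H^2(\ZZ/2,\CC^*)=0$. The category of equivariant objects is smooth and
proper over $B$, and its formation commutes with base change. Hence the
Hochschild homology of its fibres has constant dimension in each degree
(\cite{mathew}, \cite[sec.~3]{perry}).

Let $\cA$ be the equivariant category of a fibre $S$. We write
$\pi_*\colon\cA\to D(S)$ for the forgetful functor and $\pi^*$ for its
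two-sided adjoint. Then
\begin{equation*}
\pi_*\pi^*R=R\oplus\tau R,\qquad \pi^*\pi_*G=G\oplus(G\otimes\sgn).
\end{equation*}
A $\tau$-invariant stability condition induces one on $\cA$, for which
$G$ is semistable if and only if $\pi_*G$ is \cite{mms}. We always
assume that $\tau$ acts trivially on $H^{2,0}(S)$. Then $\cA$ is
$2$-Calabi--Yau \cite{bo}, and its Serre trace
$\tr\colon\Ext^2(G,G)\to\CC$ is the restriction of the one on $S$.

We will use two standard consequences.

Firstly, the obstruction to deforming a semistable $G$ is the invariant
class that obstructs $\pi_*G$. Indeed, once $\pi_*G$ lifts, averaging
produces an equivariant lift. The trace of this class is the
obstruction to deforming $\det\pi_*G$ \cite{mukai,ht}. So if this line
bundle extends to $\cS$, all obstructions have trace zero. Then stable
objects are unobstructed over $B$, and the stack of objects of $\cA$
has dimension at least $1-\chi(G,G)$ at any semistable $G$.

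Secondly, the positivity lemma of Bayer and Macr\`i \cite{bm} holds in
$\cA$. Namely, let $\cE$ be a family of semistable objects $\cE_c$ over
a smooth projective curve $C$, whose general members are stable and not
all isomorphic. Then
\begin{equation}\label{eq:positivity}
\operatorname{Im}\bigl(-Z(R\Gamma(C,\cE))/Z(\cE_c)\bigr)>0.
\end{equation}
This follows from the lemma on $S$. For $G$ is a summand of
$\pi^*\pi_*G$, so only finitely many stable $G$ have $\pi_*G$ in a
given S-equivalence class.

\subsection{The Mukai form}\label{sec:form}

For $G\in\cA$, Serre duality gives a symplectic form
$\langle\xi,\xi'\rangle=\tr(\xi\circ\xi')$ on $\Ext^1(G,G)$. Let
$H=\HH^1(\cA)$ be the space of first order deformations of the identity
functor. An element $\alpha\in H$ induces a class
$\alpha_G\in\Ext^1(G,G)$ for every $G$.

Consider a finite diagram of exact triangles in $\cA$ that moves in a
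family over a smooth variety $T$. Fix $t\in T$ and put
$V=T_tT\oplus H$. Every vector in $V$ deforms the whole diagram to
first order. So each object $G$ of the diagram comes with a linear map
$V\to\Ext^1(G,G)$, and we write $\omega_G$ for the pullback of the
symplectic form to $V$. A deformation of a triangle $G'\to G\to G''$ is
represented by a triangular matrix, and so
\begin{equation*}
\omega_G=\omega_{G'}+\omega_{G''},\qquad \omega_{G[1]}=-\omega_G.
\end{equation*}
In particular, if the diagram contains a filtration of $G$ with stable
quotients $G_i$, then
\begin{equation}\label{eq:upper}
\rank\omega_G\le\sum_i\dim\Ext^1(G_i,G_i)=\sum_i\bigl(2-\chi(G_i,G_i)\bigr).
\end{equation}
Lower bounds will come from linear algebra: a symplectic form of rank
$k$ has rank at least $k-2c$ on a subspace of codimension $c$.

Families arise as follows. Let $\Sigma$ be an irreducible variety
parametrizing objects $F$, and let finitely many constant objects be
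given. Choose a countable algebraically closed field of definition for
all this. We call $F\in\Sigma$ \emph{very general} if it is a generic
point over that field. Any finite diagram involving a very general $F$
spreads out to a family over a smooth variety $T$, \'etale over
$\Sigma$, in which the constant objects remain constant. We then have
$V=T_F\Sigma\oplus H$.

\subsection{Moduli of complexes on an abelian surface}

Let $A$ be an abelian surface, and let $\Lambda=H^{ev}(A,\ZZ)$ be its
Mukai lattice. It is even and unimodular, of signature $(4,4)$. On a
moduli space of objects of class $v$ we have Mukai's homomorphism
$\theta$ from $v^\perp$ to $H^2$. We normalize it so that $\theta([F])$
is the class of $\det\RHom(F,\cE)^{-1}$, where $\cE$ is the universal
family.

Given orthogonal vectors $v,w\in\Lambda$ of positive square, we call
$a\in\Lambda$ a \emph{wall class} if
\begin{equation*}
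(a,w)=0,\qquad a^2\ge0,\qquad (v-a)^2\ge0,\qquad 0<(a,v)<v^2.
\end{equation*}

\begin{theorem}[Yoshioka; Mongardi and Pacienza]\label{thm:yoshioka}
Let $(X,L)$ be as in theorem \ref{thm:main}. There are an abelian
surface $A$, orthogonal algebraic classes $v,w\in\Lambda$ with $v$
primitive, $v^2=2n+2$ and $w^2>0$, and a stability condition $\sigma_A$
on $D(A)$ with central charge $w+iv$, such that the following holds.
\begin{enumerate}
\item All semistable objects of class $v$ are stable. Their moduli
space $M_0$ is smooth, connected and projective, and $\theta(w)$ is
ample on it. The Mukai vector of the universal family identifies
$H^1(M_0,\QQ)$ with $H^{odd}(A,\QQ)$.
\item For an Albanese fibre $X_0$ of $M_0$, the map
$\theta\colon v^\perp\to H^2(X_0,\ZZ)$ is a Hodge isometry. The pair
$(X,L)$ is a polarized deformation of $(X_0,\theta(w))$.
\item No period of a polarized deformation of $(X_0,\theta(w))$ is
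orthogonal to a wall class.
\item There are semistable objects of class $mw$ for every $m>0$.
\end{enumerate}
\end{theorem}

This combines several results. By \cite{mp}, the pair $(X,L)$ has a
polarized deformation that is birational to a generalized Kummer
variety. By \cite{yoshioka1,myy,yoshioka2}, such a manifold is an
Albanese fibre of a moduli space of stable objects, and each of its
ample classes is $\theta(w)$ for a generic stability condition with
central charge $w+iy$, where $w\perp v,y$. These papers also give (1)
and (4). Item (3) is Yoshioka's description of the ample cone, together
with the deformation invariance of its walls \cite{mongardi,klm}.
Finally, we may move $y$ to $v$ inside the positive cone of $w^\perp$.
No strictly semistable object appears on the way, since any of its
stable factors would give a wall class.

\section{Construction}\label{sec:construction}

Fix $(X,L)$, and let $A$, $v$ and $w$ be as in theorem
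\ref{thm:yoshioka}. When $X$ has Picard number one, it is not an
Albanese fibre of a moduli space on any abelian surface. So we cannot
deform $A$ along with $X_0$. But $D(A)$ is the equivariant category of
an involution on the derived category of the Kummer K3 surface, and
this pair does deform along with $X_0$. The outcome is the following
statement, which is all that section \ref{sec:theta} uses.

\begin{theorem}\label{thm:category}
There is a category $\cA$ as in section \ref{sec:equivariant}, with a
stability condition and an additive class map
$G\mapsto[G]\in\Lambda$, such that:
\begin{enumerate}
\item The central charge is $w+iv$, we have
$\chi(G,G')=-([G],[G'])$, and
\begin{equation}\label{eq:hodge}
[G]^2\le\frac{(w,[G])^2}{w^2}+\frac{(v,[G])^2}{v^2}.
\end{equation}
\item All semistable objects of class $v$ and phase $1/2$ are stable.
Their moduli space $M$ is smooth and projective, and $X$ is a fibre of
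its Albanese map. If a family $\cE$ over a smooth projective curve $C$
induces $f\colon C\to X$, then $\deg f^*L=(w,[R\Gamma(C,\cE)])$.
\item The space $H=\HH^1(\cA)$ has dimension $4$. The form
$\omega(\alpha,\alpha')=\langle\alpha_E,\alpha'_E\rangle$ on $H$ is
nondegenerate and independent of $E\in X$.
\item For $m\ge3$, the moduli space $M_m$ of stable objects of class
$mw$ and phase $0$ is smooth of pure dimension $m^2w^2+2$. For each
$E\in X$ there is an $F\in M_m$ with $\Hom(F,E)\ne0$.
\end{enumerate}
\end{theorem}

\subsection{The Kummer surface}

Let $S_0$ be the Kummer K3 surface of $A$, with Mukai lattice $\tL$. By
\cite{bkr}, $D(S_0)$ is the derived category of the stack $[A/\pm1]$,
and $\tL$ is the equivariant topological K-group of $A$. Tensoring with
the sign character defines an action $\tau$ of $\ZZ/2$ on $D(S_0)$,
whose equivariant category is $D(A)$ \cite{elagin}. The functors
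$\pi_*$ and $\pi^*$ are those of the quotient map
$\pi\colon A\to[A/\pm1]$. They induce adjoint maps of lattices, with
$\pi^*\pi_*=2$ and $\pi_*\pi^*=1+\tau$.

The stability condition $\sigma_A$ is invariant under $-1$. It induces
a $\tau$-invariant stability condition $\sigma_0$ on $D(S_0)$, with
central charge
\begin{equation*}
Z=\pi_*w+i\pi_*v,
\end{equation*}
and $\sigma_0$ lies in $\Stab^\dagger(S_0)$ \cite{mms,bo}.

\begin{lemma}\label{lem:lattice}
The $\tau$-invariant part of $\tL$ is $\pi_*\Lambda$. If $\delta\in\tL$
is a root, then $\pi^*\delta\ne0$ and $(\pi^*\delta)^2\ge0$.
\end{lemma}

\begin{proof}
For $y\in\tL$ and $x\in A[2]$, let $f_y(x)$ be the trace of $-1$ on the
fibre of $y$ at $x$. These sixteen integers all have the parity of the
rank of $\pi^*y$. The Lefschetz formula reads
\begin{equation*}
(y,y')=\frac12(\pi^*y,\pi^*y')-\frac18\sum_{x}f_y(x)f_{y'}(x).
\end{equation*}
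The map $\pi^*$ is surjective, because $\Lambda$ is generated by
topological line bundles and these admit linearizations. So if $f_y=0$,
then $\pi^*y$ pairs evenly with $\Lambda$, and $\pi^*y=2a$ for some
$a\in\Lambda$. For invariant $y$ we do have $f_y=0$, and
$2y=\pi_*\pi^*y$ gives $y=\pi_*a$.

Let $\delta$ be a root. If $\pi^*\delta=0$, then $\delta$ is orthogonal
to $Z$ and to the period of $S_0$, contradicting
$\sigma_0\in\Stab^\dagger(S_0)$. Next, the even integer
$(\pi^*\delta)^2$ equals $-4+\frac14\sum f_\delta(x)^2$. If it is
negative, the sum is $0$ or $8$. In the first case
$\pi^*\delta\in2\Lambda$ has square $-4$, which is impossible. In the
second case $f_\delta$ is $\pm2$ at two points $x_1,x_2$ and zero
elsewhere. Choose a linearized $2$-torsion line bundle $P$ with trace
$1$ at $x_1$ and $-1$ at $x_2$. Then $(\delta,[\OO]-[P])=\pm\frac12$,
which is absurd.
\end{proof}

\subsection{A family of involutions}

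Put $\Lambda'=\{v,w\}^\perp\subset\Lambda$. Let $\Omega$ be the
component of its period domain that contains the period $z_0$ of $A$.
By theorem \ref{thm:yoshioka}, the pair $(X,L)$ has a period
$z_1\in\Omega$.

The lattice $N=(\pi_*\Lambda')^\perp\subset\tL$ has signature $(2,16)$,
and its discriminant group is generated by six elements. Hence
$N=U\oplus N'$ with $U$ a hyperbolic plane \cite[cor.~1.13.5]{nikulin}.
Regard $U$ as $H^0\oplus H^4$ and $U^\perp$ as $H^2$. Then $\pi_*z$ is
the period of a projective K3 surface for every $z\in\Omega$. As
$\pi_*\Lambda'$ contains no roots, we can choose $h\in N'$ with $h^2>0$
that is orthogonal to no algebraic root in $U^\perp$ at $z_0$ or $z_1$.

Let $\Gamma\subset O(\Lambda')$ be a sufficiently small subgroup of
finite index preserving $\Omega$. It acts on $\tL$, fixing $N$, and on
$v^\perp$ by polarized monodromy operators of $(X_0,\theta(w))$
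\cite{markman}. From $\Omega/\Gamma$, remove the periods orthogonal to
a root of $U^\perp\cap h^\perp$ or to a wall class. This removes
finitely many Heegner divisors, and keeps $z_0$ and $z_1$. The rest
carries a family of K3 surfaces polarized by $h$.

We pull this family back to a smooth connected curve $B$, with points
$b_0$ and $b_1$ over $z_0$ and $z_1$, and call it $\cS\to B$. We will
freely pass to finite covers of $B$ and delete points other than $b_0$
and $b_1$. In particular, we assume that all classes in $N$ come from
complexes on $\cS$.

\begin{lemma}\label{lem:sigma}
There is a stability condition $(\sigma_b)$ over $B$ with central
charge $Z$, such that $\sigma_b\in\Stab^\dagger(\cS_b)$ for all $b$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the set of roots that are algebraic on some fibre. The
projection to $N_\QQ$ of an algebraic class lies in $N^\vee$, and its
square is at least that of the class. Let $\mathcal P\subset N_\CC$
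consist of the vectors that span a positive plane, oriented like $Z$,
and are orthogonal to no element of $\Delta$. The removed hyperplanes
are locally finite, so $\mathcal P$ is connected.

We have $Z\in\mathcal P$. Indeed, if $\delta\in\Delta$ were orthogonal
to $Z$, then $\pi^*\delta$ would be orthogonal to $v$, $w$ and a period
$z$. It would thus lie in a negative definite space, contradicting
lemma \ref{lem:lattice}. We also have $\exp(ith)\in\mathcal P$ for
$t\gg0$, after changing the sign of the marking on $U$ if necessary.

Let $Z'\in\mathcal P$. Then $|Z'|$ has a positive lower bound on
$\Delta$. Stable objects on a K3 surface have square at least $-2$. So
for large $c$, the form $a^2+c|Z'(a)|^2$ on $N_\RR$ gives the support
property for every stability condition over $B$ with central charge
$Z'$. By theorem \ref{thm:families}, paths in $\mathcal P$ lift to
stability conditions over $B$. We lift a path $\gamma$ from $\exp(ith)$
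to $Z$, starting at the standard stability condition $(\sigma_b')$.
\end{proof}

The isometry $\tau$ fixes $Z$ and all the periods $\pi_*z$, and it
commutes with $\Gamma$. By theorem \ref{thm:k3}, it lifts uniquely to
an autoequivalence $\tau_b$ of $D(\cS_b)$ fixing $\sigma_b$, and
$\tau_b^2\cong\mathrm{id}$. By the same theorem, the triple
$(D(\cS_{b_0}),\sigma_{b_0},\tau_{b_0})$ is equivalent to
$(D(S_0),\sigma_0,\tau)$.

\begin{lemma}
The $\tau_b$ are the fibres of a $\ZZ/2$-action on $D(\cS)$ over $B$.
\end{lemma}

\begin{proof}
Lift the path $\tau\gamma$ backwards, starting from $(\sigma_b)$. By
uniqueness of path lifting on each fibre, we arrive at a stability
condition over $B$ with fibres $\tau_b\sigma'_b$. Its semistable
objects of phase $1$ and class $\tau[\OO_x]$ are the objects
$\tau_b(\OO_x)$. Their moduli space $\cS'\to B$ is smooth and proper.
It has a universal family, as this class pairs to $1$ with a class in
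$N$. Let $\Phi\colon D(\cS')\to D(\cS)$ be the resulting relative
equivalence.

On each fibre, $\Phi_b^{-1}\tau_b$ takes points to points. So it is a
line bundle twist followed by an isomorphism $\cS_b\to\cS'_b$. Its
action on cohomology is locally constant in $b$. By the Torelli theorem
for families, the isomorphisms form an isomorphism over $B$, and after
a base change the line bundles form a line bundle on $\cS$. Hence the
$\tau_b$ are given by a relative kernel $\cK$.

The kernel $\cK\circ\cK$ is $\OO_\Delta$ up to a line bundle from $B$,
which we trivialize by shrinking $B$. The obstruction of section
\ref{sec:equivariant} vanishes, since it does so at $b_0$.
\end{proof}

Let $\cA_b$ be the equivariant category of $D(\cS_b)$, so that
$\cA_{b_0}\cong D(A)$. We will show that $\cA=\cA_{b_1}$ satisfies
theorem \ref{thm:category}.

\subsection{Classes of objects}

By lemma \ref{lem:lattice}, for $G\in\cA_b$ there is a unique
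$[G]\in\Lambda$ such that $\pi_*[G]$ is the Mukai vector of $\pi_*G$.
After dividing by two, the induced stability condition on $\cA_b$ has
central charge $w+iv$. At $b_0$ it is $\sigma_A$. The class $[G]$ is
orthogonal to the period of $b$, and \eqref{eq:hodge} follows from the
signature of $\Lambda$. The next lemma completes the proof of item (1).

\begin{lemma}\label{lem:classes}
In each $\cA_b$ we have $\chi(G,G')=-([G],[G'])$. Every stable object
satisfies $[G]^2\ge0$, and every semistable object of class $v$ is
stable.
\end{lemma}

\begin{proof}
The space $\HH_0(\cA_b)$ has dimension $6$, as it does for $A$. The map
$\pi_*\pi^*=1+\tau$ on $\HH_0(\cS_b)$ has rank $6$, so $\pi_*$ is
injective on $\HH_0(\cA_b)$. Thus $G'$ and $G'\otimes\sgn$ have the
same Chern character. By Riemann--Roch \cite{shklyarov}, the numbers
$\chi(G,G')$ and $\chi(G,G'\otimes\sgn)$ are equal. Their sum is
$\chi(\pi_*G,\pi_*G')=-2([G],[G'])$.

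Let $G$ be stable with $[G]^2<0$. Then $[G]^2=-2$ and $\Ext^1(G,G)=0$.
Since $\chi(G,G\otimes\sgn)=2$, the stable objects $G$ and
$G\otimes\sgn$ are isomorphic. So the endomorphism algebra of $\pi_*G$
is $\CC\times\CC$, with $\tau$ exchanging the factors, and $G=\pi^*R$
for a simple semistable object $R$. As $\Ext^1(R,R)$ is a summand of
$\Ext^1(G,G)$, the Mukai vector of $R$ is a root $\delta$ with
$\pi^*\delta=[G]$. This contradicts lemma \ref{lem:lattice}.

Finally, consider a strictly semistable object of class $v$. The
classes of its stable factors lie in the closed positive cone of the
algebraic part of $w^\perp$. So each of them is a wall class orthogonal
to the period, and we have removed such periods.
\end{proof}

\subsection{The moduli space}

For $u\in\ZZ v+\ZZ w$, let $\cM(u)\to B$ be the stack of semistable
equivariant objects of class $u$ and fixed phase. It is the fixed stack
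of $\ZZ/2$ acting on a stack from theorem \ref{thm:families}, so it is
algebraic and of finite type. It is smooth over $B$ at stable objects,
by section \ref{sec:equivariant}.

It also satisfies the existence part of the valuative criterion. To see
this, let $G$ be a family over a punctured curve. After a base change,
extend $\pi_*G$ to a semistable family $R$. Away from the puncture, $G$
is a quotient of $\pi^*R$. This quotient has a unique flat extension,
which is equivariant by uniqueness. Its special fibre is a quotient of
a semistable object of the same phase, so it is semistable.

\begin{proof}[Proof of item (2)]
By lemma \ref{lem:classes}, the stack $\cM(v)$ consists of stable
objects. Its coarse space is therefore smooth and proper over $B$. The
fibre over $b_0$ is $M_0$. Each fibre $M_b$ carries Mukai's symplectic
form, so its canonical bundle is trivial.

Define $\theta\colon v^\perp\to H^2(M_b,\QQ)$ by applying Mukai's
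homomorphism for $\cS_b$ to $\frac12\pi_*a$, for $a\in v^\perp$. This
is a morphism of Hodge structures. It is locally constant in $b$, and
at $b_0$ it is the map of theorem \ref{thm:yoshioka}. The class
$2\theta(w)$ is that of a line bundle, and $\theta(w)$ has degree
$(w,[R\Gamma(C,\cE)])$ on a curve $C$. This is positive by
\eqref{eq:positivity}. The top self-intersection is positive as well,
since this holds on $M_0$. By the base point free theorem, in the form
\cite[thm.~2.1]{fujino} applied on a projective modification of $M_b$,
the class $\theta(w)$ is semiample. Hence it is ample.

The Albanese maps of the $M_b$ are thus smooth fibrations
\cite{beauville}, and their fibres $(X_b,\theta(w))$ are polarized
deformations of $(X_0,\theta(w))$. The fibre $X_{b_1}$ has period $z_1$
modulo $\Gamma$. By the polarized Torelli theorem
\cite{verbitsky,markman}, we have $(X_{b_1},\theta(w))\cong(X,L)$.
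\end{proof}

\begin{proof}[Proof of item (3)]
Take a quasi-universal family $\cE$ and consider the functor
$\Psi=\RHom(\cE,-)\colon\cA_b\to D(M_b)$. The map
$E\mapsto\det\Psi(E)$ induces a homomorphism from the Albanese variety
of $M_b$ to $\Pic^0(M_b)$. It is given by the $H^1\otimes H^1$
component of a first Chern class on $M_b\times M_b$. At $b_0$,
Grothendieck--Riemann--Roch and theorem \ref{thm:yoshioka}(1) identify
this component with a nonzero multiple of the Mukai pairing on
$H^{odd}(A,\QQ)$. So the homomorphism is an isogeny at $b_0$, and
therefore at every $b$.

Now let $b=b_1$ and $E\in X$. The differential
\begin{equation*}
\Ext^1(E,E)\to H^1(M,\OO_M),\qquad \xi\mapsto\tr\Psi(\xi),
\end{equation*}
has rank $4$ and kernel $T_EX$. It factors through the trace map
$\Ext^1(E,E)\to\HH_{-1}(\cA)$, whose target has dimension $4$. So the
trace map is surjective with kernel $T_EX$. By Serre duality, its
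transpose is the map $H\to\Ext^1(E,E)$. Hence $H$ maps isomorphically
onto $(T_EX)^\perp$. This subspace is symplectic, because a finite
\'etale cover of $M$ is the product of $X$ and a torus, and
$H^{1,0}(X)=0$. Finally, $\langle\alpha_E,\alpha_E'\rangle$ is a
regular function of $E\in X$, so it is constant.
\end{proof}

\subsection{Objects of phase zero}

Let $u=mw$ with $m\ge3$. The following estimate is modelled on
Crawley-Boevey's for quivers \cite{cb}.

\begin{lemma}\label{lem:strict}
The stack $\cM(u)_b$ has dimension at least $u^2+1$ at every point, and
its strictly semistable locus has dimension at most $u^2-1$.
\end{lemma}

\begin{proof}
The first claim was noted in section \ref{sec:equivariant}. Let $F$ be
very general in a component of the strictly semistable locus, of
dimension $s$, and put $e=\dim\Hom(F,F)$. The tangent space of the
reduced component is a subspace of dimension $s+e$ in $\Ext^1(F,F)$,
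which has dimension $u^2+2e$. So $\rank\omega_F\ge2s-u^2$.

Let $u_1,\dots,u_k$ be the classes of the stable factors of $F$, where
$k\ge2$. They lie in the closed positive cone of the algebraic part of
$v^\perp$. We claim that $(u_i,u-u_i)\ge3$. If $u_i$ or $u-u_i$ is
isotropic, the product is a positive multiple of $m$. Otherwise both
squares are at least $2$. By the Hodge index inequality, a product of
at most $2$ would then force $u^2=8$, whereas $u^2\ge18$. This proves
the claim, and \eqref{eq:upper} gives
\begin{equation*}
2s-u^2\le\sum_i(u_i^2+2)=u^2-\sum_i(u_i,u-u_i)+2k\le u^2-2.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of item (4)]
The stack $\cM(u)_{b_0}$ is nonempty, so by the lemma it contains
stable objects. These deform over $B$, and specialize to semistable
objects over $b_1$. By the lemma again, $M_m$ is nonempty. It is smooth
of dimension $u^2+2$, as stable objects are unobstructed.

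Take a curve in $M_m$ and, after a finite cover, extend it to a family
$\mathcal F$ of semistable objects over a projective curve $C$. By
\eqref{eq:positivity}, we have $\chi(E,R\Gamma(C,\mathcal F))\ne0$. So
$\RHom(F,E)\ne0$ for some member $F$. For reasons of phase,
$\RHom(F,E)$ has cohomology in degrees $0$ and $1$ only, and its Euler
characteristic is zero. Hence the locus in $\cM(u)_{b_1}$ where
$\Hom(F,E)\neq0$ is nonempty, and it is locally cut out by one
determinant. Its dimension is at least $u^2$, so it contains stable
objects.
\end{proof}

\section{Theta functions}\label{sec:theta}

We now work in the category $\cA$ of theorem \ref{thm:category}.
Subobjects and quotients are taken in the heart of objects with phases
in $(0,1]$. It is convenient to use the language of sheaves on a curve,
with
\begin{equation*}
\rk G=(v,[G]),\qquad \deg G=-(w,[G]).
\end{equation*}
Stability is then slope stability. Objects of rank zero are called
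torsion, and nonzero ones have positive degree. The objects $E\in X$
have rank $v^2=2n+2$ and degree $0$. For $F\in M_m$, the shift $F[1]$
is a simple object of the heart, and is torsion of degree $mw^2$. In
this notation, \eqref{eq:upper} and \eqref{eq:hodge} give
\begin{equation}\label{eq:bound}
\rank\omega_G\le\sum_i\Bigl(\frac{(\deg G_i)^2}{w^2}
+\frac{(\rk G_i)^2}{v^2}+2\Bigr)
\end{equation}
for any filtration of $G$ with stable quotients $G_i$.

Let $F$ be semistable of class $mw$ and phase $0$. Locally on $X$, the
complex $\RHom(F,\cE)$ is given by a square matrix. Its determinant is
a section $\theta_F$ of a line bundle on $X$, which is $L^m$ by the
degree formula in theorem \ref{thm:category}(2). This section vanishes
at $E$ precisely when $F$ lies in
\begin{equation*}
\Theta_E=\{F\mid\Hom(F,E)\ne0\}.
\end{equation*}

Here is the plan. For maps $\phi\colon F\to E$ and
$\psi\colon E\to F'[1]$, we show that $\psi\phi$ does not vanish when
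$F$ and $F'$ are general in divisors of their moduli spaces. The case
$F'=F$ gives global generation. The case of independent $F$ and $F'$
shows that an extension of one by the other can be deformed so as to
separate points and tangent vectors.

\subsection{Cones and kernels}

Let $m\ge n+1$ and $E\in X$. Let $\Sigma\subset M_m$ be irreducible of
codimension at most one, and let $F\in\Sigma$ be very general. Put
$d=mw^2$, so that $\dim M_m=md+2$. Note that
\begin{equation*}
m\ge3,\qquad w^2\ge2,\qquad 6\le v^2\le2m\le d.
\end{equation*}
Nonzero maps $\phi\colon F\to E$ and $\psi\colon E\to F[1]$ give exact
sequences
\begin{equation*}
0\to E\to Q\to F[1]\to0,\qquad 0\to K\to E\to F[1]\to0,
\end{equation*}
where $Q$ is the cone of $\phi$ and $K$ is the kernel of $\psi$. Both
have rank $v^2$, and both are torsion free, as the first sequence does
not split.

The map
\begin{equation*}
T_F\Sigma\oplus H\to\Ext^1(F,F)\oplus H,\qquad
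(\eta,\alpha)\mapsto(\eta+\alpha_F,\alpha)
\end{equation*}
has cokernel of dimension at most one. So for every nondegenerate
$2$-form $\omega'$ on $H$,
\begin{equation}\label{eq:lower}
\rank(\omega'\pm\omega_F)\ge md+4.
\end{equation}
This applies to $\omega_Q=\omega-\omega_F$ and to
$\omega_K=\omega+\omega_F$.

\begin{lemma}\label{lem:sub}
Every subobject of $Q$ of positive degree has rank $v^2$. Every
quotient of $K$ of negative degree has rank $v^2$.
\end{lemma}

\begin{proof}
Suppose $G\subset Q$ has positive degree and rank less than $v^2$.
Passing to its first stable factor, we may assume that $G$ is stable.
It is not contained in $E$, so it maps onto $F[1]$, and $Q/G$ is the
quotient of $E$ by $G\cap E\ne0$. As $E$ is stable, all stable factors
of $Q/G$ have positive degree.

Thus $Q$ has a filtration with $j+1$ stable quotients, for some
$1\le j\le d-1$. Their degrees are positive with sum $d$. Their ranks
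have sum $v^2$, and at least two of the ranks are positive. Now
\eqref{eq:lower} and \eqref{eq:bound} give
\begin{equation*}
md+4\le\frac{(d-j)^2+j}{w^2}+\frac{(v^2-1)^2+1}{v^2}+2j+2.
\end{equation*}
The right hand side is convex in $j$. For $j=1$ it equals
\begin{equation*}
md+2+(v^2-2m)+\frac2{w^2}+\frac2{v^2}<md+4.
\end{equation*}
For $j=d-1$ it is at most $2d+3m-1$. This is also less than $md+4$,
because $(m-2)d\ge2m(m-2)>3m-5$. We have a contradiction.

If $K$ has a quotient of negative degree and rank less than $v^2$, it
has a stable one. The kernel is a proper subobject of $E$, so all its
stable factors have negative degree. The same estimate applies, with
the signs of the degrees reversed.
\end{proof}

\subsection{Global generation}

We keep $m$, $E$, $\Sigma$ and $F$ as above.

\begin{proposition}\label{prop:hecke}
If $\phi\colon F\to E$ and $\psi\colon E\to F[1]$ are nonzero, then
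$\psi\phi\ne0$.
\end{proposition}

\begin{proof}
Suppose $\psi\phi=0$. Then $\psi$ extends to $Q$. Together with the
projection, the extension spans a pencil of surjections $Q\to F[1]$.
Define a family $\cE$ on $\PP^1$ by the triangle
\begin{equation*}
\cE\to Q\otimes\OO\to F[1]\otimes\OO(1).
\end{equation*}
Its members are subobjects of $Q$ of class $v$. By lemma \ref{lem:sub}
they are semistable, hence stable. One of them is $E$, so we obtain
$f\colon\PP^1\to M$ with $f(0)=E$. The image is a rational curve, so it
lies in the Albanese fibre $X$.

We have $R\Gamma(\PP^1,\cE(-1))\cong F$. It follows that
$\deg f^*L=d$. It also follows that $f$ determines $F$, since $f$
determines $\cE$ up to a twist, and only one twist gives the class
$mw$. Letting $F$ move in $\Sigma$, and reparametrizing, we obtain an
irreducible family of such maps $f$, of dimension at least
\begin{equation*}
\dim\Sigma+2\ge md+3.
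\end{equation*}

Let $Y\subset X$ be the closure of the union of these curves, and let
$T$ be a smooth parameter space for them. Every $2$-form on
$T\times\PP^1$ comes from $T$, and $T\times\{0\}$ is contracted to $E$.
So $Y$ is isotropic, and $k=\dim Y\le n$. Let $\widetilde Y\to Y$ be a
resolution. The general $f$ lifts to a free curve on $\widetilde Y$, at
which the space of maps has dimension $k-K_{\widetilde Y}\cdot f$.

If $K_{\widetilde Y}\otimes L^j$ has a nonzero section for some
$1\le j\le k$, then $-K_{\widetilde Y}\cdot f\le nd$. Hence
$md+3\le nd+n$, which is false.

Otherwise, by a theorem of Fujita \cite[thm.~2.2]{fujita2}, there is a
birational morphism $\widetilde Y\to\PP^k$ under which $\OO(1)$ pulls
back to $L$. As $L$ is ample on $Y$, the normalization of $Y$ is then
$\PP^k$. Our maps lift to maps $\PP^1\to\PP^k$ of degree $d$ that send
$0$ into a fixed finite set. These form a family of dimension
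$(k+1)d\le md$, again a contradiction.
\end{proof}

\begin{corollary}\label{cor:divisor}
For $m\ge n+1$ and $E\in X$, the locus $\Theta_E$ is a nonempty divisor
in $M_m$. At a very general point $F$ of any of its components,
$\Hom(F,E)$ is one-dimensional.
\end{corollary}

\begin{proof}
By theorem \ref{thm:category}(4), the locus is nonempty. Each component
$\Sigma$ has codimension at most one. Let $F\in\Sigma$ be very general,
and let $\phi\colon F\to E$ be nonzero. Since $\phi$ spreads out over
$\Sigma$, we have $\phi\eta=0$ for all $\eta\in T_F\Sigma$. So
$\psi\mapsto\psi\phi$ maps $\Ext^1(E,F)$ to
$(T_F\Sigma)^\perp\subset\Ext^1(F,F)$, and it is injective by
proposition \ref{prop:hecke}. As $\chi(F,E)=0$, we conclude that
\begin{equation*}
1\le\dim\Hom(F,E)=\dim\Ext^1(E,F)\le\operatorname{codim}\Sigma\le1.
\qedhere
\end{equation*}
\end{proof}

In particular, some $\theta_F$ is nonzero at $E$. This proves the first
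part of theorem \ref{thm:main}.

\subsection{Monads}

Let $\zeta\subset X$ be a subscheme of length one or two, with
universal family $\cE_\zeta$, and put $E_\zeta=R\Gamma(\zeta,\cE_\zeta)$.
This is a point of $X$, a direct sum of two distinct points, or a
nonsplit self-extension of a point. Its stable quotients of degree zero
are the restrictions $E_\zeta\to E$ to the points of $\zeta$.

Let $m,m'\ge n+1$, and put $d=mw^2$ and $d'=m'w^2$. Let
$\Sigma\subset M_m$ and $\Sigma'\subset M_{m'}$ be irreducible
divisors, and let $(F,F')$ be very general in $\Sigma\times\Sigma'$.

\begin{proposition}\label{prop:monad}
Suppose $\phi\colon F\to E_\zeta$ is nonzero at every point of $\zeta$,
and $\psi\colon E_\zeta\to F'[1]$ is nonzero. Then $\psi\phi\ne0$.
\end{proposition}

\begin{proof}
Suppose $\psi\phi=0$. If $\psi$ kills a nonzero subobject of degree
zero, we may pass to the quotient and replace $\zeta$ by a point. So we
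assume that it kills no such subobject. Extend $\psi$ to the cone of
$\phi$, and let $G$ be the kernel of the extension. It is torsion free,
of degree $d-d'$ and rank at most $2v^2$.

On $V=T_F\Sigma\oplus T_{F'}\Sigma'\oplus H$ we have
$\omega_G=l\omega-\omega_F+\omega_{F'}$, where $l$ is the length of
$\zeta$. The map $V\to\Ext^1(F,F)\oplus\Ext^1(F',F')\oplus H$ has a
cokernel of dimension two, so
\begin{equation}\label{eq:lower2}
\rank\omega_G\ge md+m'd'+4.
\end{equation}

We first show that $G$ has stable factors of both positive and negative
degree. If not, the squares of their degrees have sum at most
$(d-d')^2$. Moreover $r^2/v^2+2\le r(2+1/v^2)$ for $1\le r\le2v^2$. So
\eqref{eq:bound} gives
\begin{equation*}
\rank\omega_G\le(m-m')^2w^2+4v^2+2.
\end{equation*}
With \eqref{eq:lower2}, this yields $2mm'w^2+2\le4v^2=8(n+1)$, which is
false.

Hence $G$ has a stable subobject $G_+$ of positive degree and a stable
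quotient $G_-$ of negative degree, namely its first and last stable
factors. If $l=2$, choose an exact sequence
$0\to E_1\to E_\zeta\to E_2\to0$ with $E_i\in X$. If $l=1$, put
$E_1=E_2=E_\zeta$. Let $K$ be the kernel of $\psi$ on $E_1$, and let
$Q$ be the cone of $F\to E_2$. For $l=2$ there is an exact sequence
\begin{equation*}
0\to K\to G\to Q\to0,
\end{equation*}
and for $l=1$ we have $K\subset G\subset Q$ with $G/K=F[1]$.

No subobject of $K$ has positive degree, and no quotient of $Q$ or of
$F[1]$ has negative degree. So the maps $G_+\to Q$ and $K\to G_-$ are
nonzero. Their images have positive and negative degree respectively,
and hence have rank $v^2$ by lemma \ref{lem:sub}. It follows that
$l=2$, that $G_+$ and $G_-$ are the only stable factors of $G$, and
that both have rank $v^2$. We obtain exact sequences
\begin{equation}\label{eq:W}
0\to G_+\to Q\to W\to0,\qquad 0\to K\to G_-\to W\to0
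\end{equation}
with $W$ torsion. If $W$ were zero, then $G_+\cap E_\zeta\cong E_2$
would be a subobject of degree zero killed by $\psi$. So $x=\deg W$ is
positive.

We have $\deg G_+=d-x>0$ and $\deg G_-=x-d'<0$. By \eqref{eq:bound},
\begin{equation*}
\rank\omega_{G_+}\le\frac{(d-x)^2}{w^2}+v^2+2,\qquad
\rank\omega_{G_-}\le\frac{(d'-x)^2}{w^2}+v^2+2.
\end{equation*}
For $x\ge2$ these bounds are less than $md+2$ and $m'd'+2$,
contradicting \eqref{eq:lower2}. So $x=1$, and $W$ is stable. Rounding
down, we find
\begin{equation}\label{eq:last}
\rank\omega_{G_+}\le md+2,\quad\rank\omega_{G_-}\le m'd'+2,\quad
\rank\omega_W\le2.
\end{equation}

It remains to exclude this case. The form
$\omega_Q=\omega_{G_+}+\omega_W$ has rank at least $md+4$, by
\eqref{eq:lower}. In view of \eqref{eq:last}, its kernel is then the
intersection of the kernels of the two summands. As
$\omega_Q=\omega-\omega_F$, this kernel contains $T_{F'}\Sigma'$. So
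$T_{F'}\Sigma'$ lies in the kernel of $\omega_W$. The same argument for
$\omega_K=\omega_{G_-}-\omega_W$ shows that $T_F\Sigma$ does too.

Thus $\omega_W$ is the pullback of a form $\beta$ on $H$, with
$\beta\wedge\beta=0$. By \eqref{eq:W},
\begin{equation*}
\omega_{G_+}=(\omega-\beta)-\omega_F,\qquad
\omega_{G_-}=(\omega+\beta)+\omega_{F'}.
\end{equation*}
The $4$-forms $(\omega-\beta)^2$ and $(\omega+\beta)^2$ have sum
$2\omega^2\ne0$. So one of $\omega\pm\beta$ is nondegenerate, and
\eqref{eq:lower} contradicts \eqref{eq:last}.
\end{proof}

\subsection{The embedding}

Let $m\ge2n+2$, and write $m=m_1+m_2$ with $m_1,m_2\ge n+1$. Let
$\zeta\subset X$ have length two, with coordinate ring $R$. We
trivialize $L$ on $\zeta$ and suppose, for a contradiction, that the
restriction $H^0(X,L^m)\to R$ is not surjective. By global generation,
its image is a line spanned by a unit. The same then holds for
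$L^{m_1}$ and $L^{m_2}$, as each of them has a section that is a unit
on $\zeta$.

Fix a point $E\in\zeta$, choose components $\Sigma_i$ of
$\Theta_E\subset M_{m_i}$, and let $(F_1,F_2)$ be very general in
$\Sigma_1\times\Sigma_2$. The restriction of $\theta_{F_i}$ to $\zeta$
is not a unit, so it is zero. Hence corollary \ref{cor:divisor} applies
to $\Sigma_i$ at every point of $\zeta$. The complex
$\RHom(F_i,\cE_\zeta)$ is therefore given by a $1\times1$ matrix, and
this matrix is zero. So $\Hom(F_i,E_\zeta)$ and $\Ext^1(F_i,E_\zeta)$
are free $R$-modules of rank one, and a generator
$\phi_i\colon F_i\to E_\zeta$ is nonzero at every point of $\zeta$.

Composition with $\phi_1$ and $\phi_2$ defines linear maps
\begin{align*}
\mu_1\colon\Ext^1(F_2,F_1)&\to\Ext^1(F_2,E_\zeta)\cong R,\\
\mu_2\colon\Ext^1(F_1,F_2)&\to\Ext^1(F_1,E_\zeta)\cong R.
\end{align*}
Their Serre duals are injective by proposition \ref{prop:monad}, so
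both maps are surjective. Their sources are dual to each other, of
dimension $m_1m_2w^2>2$. Hence, for general $e\in\Ext^1(F_2,F_1)$, the
element $\mu_1(e)$ is a unit and $\mu_2$ is still surjective on the
hyperplane $e^\perp$. Let
\begin{equation*}
F_1\xrightarrow{\;i\;}F\xrightarrow{\;p\;}F_2
\end{equation*}
be the extension with class $e$. It is semistable of class $mw$. Since
$\mu_1(e)$ is a unit, $\Hom(F,E_\zeta)$ is free on the generator
$\phi_2p$, and $i$ identifies $\Ext^1(F,E_\zeta)$ with
$\Ext^1(F_1,E_\zeta)\cong R$.

The objects $F_1$ and $F_2$ are stable and not isomorphic. So the map
$\Ext^1(F_2,F_1)\to\Ext^1(F,F)$, $\xi\mapsto i\xi p$, has kernel
$\CC e$. Dually, $\eta\mapsto p\eta i$ maps $\Ext^1(F,F)$ onto
$e^\perp$. We can thus choose $\eta$ such that $r=\mu_2(p\eta i)$ is
neither zero nor a unit.

Let $F_\eta$ be the corresponding deformation of $F$ over
$\CC[\epsilon]/(\epsilon^2)$. As $H^1(X,\OO_X)=0$, its theta function
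has the form $\theta_F+\epsilon s$ with $s\in H^0(X,L^m)$. On the other
hand, $\RHom(F_\eta,\cE_\zeta)$ is the complex
\begin{equation*}
R[\epsilon]\xrightarrow{\;\pm\epsilon r\;}R[\epsilon].
\end{equation*}
So $s$ restricts to a unit multiple of $r$, which does not lie on any
line spanned by a unit. This contradiction shows that $L^m$ separates
every subscheme of length two, and theorem \ref{thm:main} is proved.

\section{On the bounds}

The condition $m\ge n+1$ has two sources. In lemma \ref{lem:sub} and
proposition \ref{prop:monad} it enters as $2m\ge v^2$, and in
proposition \ref{prop:hecke} it is the index of a Lagrangian $\PP^n$ in
$X$. We do not claim that either bound in theorem \ref{thm:main} is
optimal. Ampleness of $L$ was used to exclude strictly semistable
objects of class $v$, and we have not treated line bundles that are
only nef and big.

\end{document}
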